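# Tracy–Widom and Gaussian Laws for the Largest Eigenvalue of a Sum of Tensor Products of GUE Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_1,\dots,X_k,Y_1,\dots,Y_k$ be independent $N\times N$ GUE matrices, and let $\lambda_1$ be the largest eigenvalue of $k^{-1/2}\sum_{i=1}^kX_i\otimes Y_i$. We determine the limiting distribution of $\lambda_1$ when $k\ge N^{\varepsilon}$ for some $\varepsilon>0$. It is the Tracy–Widom law if $k/N^{2/3}\to\infty$, a Gaussian law if $k/N^{2/3}\to0$, and a convolution of the two if $k/N^{2/3}$ has a finite positive limit. After one scalar normalization, the largest eigenvalues converge to the Airy point process as soon as $k\ge N^{1/3+\varepsilon}$.

**KEY WORDS**: Tracy–Widom distribution, largest eigenvalue, tensor GUE model, loop equation.

## 1 Introduction

Sums of tensor products of random matrices appear in operator algebras, quantum information theory and enumerative combinatorics. The basic example is
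$$T=\frac1{\sqrt k}\sum_{i=1}^kX_i\otimes Y_i,\tag{1.1}$$
where the $X_i$ and $Y_i$ are independent $N\times N$ GUE matrices. For fixed $k$, the limiting moments of $T$ are normalized meander polynomials [9]. Hayes [14] reduced the Peterson–Thom conjecture to the convergence of norms in tensor models of this kind. Replacing $Y_i$ by $\overline{X_i}$ gives the matrix of a random completely positive map with $k$ Kraus operators [17].

Our subject is the largest eigenvalue $\lambda_1(T)$. Tracy and Widom [21] found the limit law for a GUE matrix, and the same law holds for Wigner matrices [20, 10]. The entries of $T$ have the covariances of a GUE matrix of size $N^2$, which suggests fluctuations of order $N^{-4/3}$. However, $T$ is built from only $2kN^2$ random numbers, and its entries are strongly dependent.

Earlier results concern the location of the spectrum. For fixed $k$, Belinschi and Capitaine [2] proved that $\|T\|$ converges to its free counterpart. Other proofs and extensions are in [3, 19, 7]. The best rate we know of is the upper bound of Chen, Garza-Vargas and van Handel [7], with an error of order $\sqrt{\log N/N}$. For $k\to\infty$, Lancien, Oliveira Santos and Youssef [17] proved the semicircle law for the completely positive model. The inequalities of [1] give $\|T\|\le2+o(1)$ when $k$ is a power of $N$. Fan and Ma [11] estimated the resolvent of a different Kronecker model at a fixed spectral parameter. These results do not reach the scale of the fluctuations. As far as we know, the limiting distribution of $\lambda_1(T)$ has remained open for $k\ge2$.

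In this paper we find this distribution whenever $k$ grows at least like a power of $N$, however small. The answer changes from Gaussian to Tracy–Widom at $k\asymp N^{2/3}$. The closest analogue is the transition for sparse random graphs, due to Huang, Landon and Yau [16] and He and Knowles [15]. Their arguments rest on the independence of the entries.

We now outline the proof. Write $T=RH$, where $R$ is the product of the normalized Hilbert–Schmidt norms of the two tuples. For a suitable deterministic $E_k$,
$$\lambda_1(T)-E_k=R\,\big(\lambda_1(H)-E_k\big)+E_k\,(R-1).\tag{1.2}$$
A splitting at a random edge, here $RE_k$, was used for F matrices in [13], where the second term is negligible, and for sparse matrices in [16], where it can dominate.

To study $H$ we integrate by parts alternately in the $X_i$ and the $Y_i$. This produces an expansion in $1/k$ whose terms are tensor contractions of resolvents. Bounds for such contractions in terms of operator norms were studied by Collins and Yuan [8], but resolvents have large operator norm. Our main tool bounds the contractions by *partial traces*, which remain of order one near the real axis. It allows us to continue the expansion to any order.

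We then use the self-consistent polynomial method of [18, 16], together with the idea of [15] of estimating the imaginary part of the polynomial separately. The Airy process is identified through the theorem of Bourgade and Huang [4] on loop equations.

Section 2 states the results, and Section 3 deduces the theorem on $T$ from the theorem on $H$. Section 4 contains two key lemmas. Section 5 bounds the partial traces of the resolvent, and Section 6 derives the loop equation. Section 7 proves the theorem on $H$.

## 2 The main results

We assume the following throughout.

**Condition 1.** The matrices $X_1,\dots,X_k,Y_1,\dots,Y_k$ are independent $N\times N$ GUE matrices whose entries have variance $1/N$.

**Condition 2.** $k=k(N)\ge N^\varepsilon$ for a fixed $\varepsilon>0$.

Put $n=N^2$ and $D=kn$. We write $\operatorname{tr}$ and $\langle\cdot\rangle$ for the normalized traces on $N\times N$ and $n\times n$ matrices. Define
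$$R_X^2=\frac1k\sum_i\operatorname{tr}X_i^2,\qquad R_Y^2=\frac1k\sum_i\operatorname{tr}Y_i^2,\qquad R=R_XR_Y,\qquad H=T/R .$$
Eigenvalues are listed in decreasing order. The centering is a deterministic number
$$E_k=2+\frac2k+O(k^{-2}),$$
which depends only on $k$ and $\varepsilon$. It is defined in (7.1) from a polynomial computed by a finite recursion. Let $\mathcal W$ have the Tracy–Widom distribution $F_2$, and let $\mathcal G$ be an independent standard normal variable.

**Theorem 2.1.** *Suppose that Conditions 1 and 2 hold.*

*(i) If $k/N^{2/3}\to\infty$, then $N^{4/3}(\lambda_1(T)-E_k)\Rightarrow\mathcal W$.*

*(ii) If $k/N^{2/3}\to c\in(0,\infty)$, then $N^{4/3}(\lambda_1(T)-E_k)\Rightarrow\mathcal W+2c^{-1/2}\mathcal G$.*

*(iii) If $k/N^{2/3}\to0$, then $\frac12N\sqrt k\,(\lambda_1(T)-E_k)\Rightarrow\mathcal G$.*

**Theorem 2.2.** *Suppose that Conditions 1 and 2 hold.*

*(i) For every $\delta>0$, with probability tending to one,*
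$$|\lambda_1(H)-E_k|\le N^\delta\Big(N^{-4/3}+\frac1{kN}\Big).$$

*(ii) If $k\ge N^{1/3+\varepsilon}$, then for every fixed $j$ the vector $\big(N^{4/3}(\lambda_i(H)-E_k)\big)_{i\le j}$ converges in distribution to the $j$ largest points of the Airy point process with $\beta=2$.*

**Remark 1.** The threshold is exact. Under Condition 2, $N^{4/3}(\lambda_1(T)-b_N)\Rightarrow\mathcal W$ for some deterministic $b_N$ if and only if $k/N^{2/3}\to\infty$. Indeed, the limit in Theorem 2.1(ii) has a larger variance than $\mathcal W$, and in case (iii) the sequence is not tight. In case (i) one may take $b_N=2+2/k$.

**Remark 2.** We make no claim when $k$ is bounded or grows more slowly than every power of $N$.

## 3 Proof of Theorem 2.1

Each of the two tuples is a standard Gaussian vector in a Euclidean space of dimension $D$. Hence $DR_X^2$ and $DR_Y^2$ are independent $\chi^2_D$ variables, independent of $H$. In particular $N\sqrt k\,(R-1)\Rightarrow\mathcal G$.

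By passing to subsequences we may assume that either $k\le N^{1/2}$ or $k\ge N^{1/2}$ for all $N$. If $k\le N^{1/2}$, Theorem 2.2(i) shows that the first term in (1.2) is $o\big((N\sqrt k)^{-1}\big)$ in probability. If $k\ge N^{1/2}$, Theorem 2.2(ii), with $\varepsilon$ decreased if necessary, shows that $N^{4/3}(\lambda_1(H)-E_k)\Rightarrow\mathcal W$. All three statements follow from (1.2), independence and Slutsky's theorem. ∎

## 4 Two key lemmas

An event holds *with high probability* if its probability is at least $1-N^{-C}$ for every $C$ and all large $N$. We write $A\prec B$ or $A=O_\prec(B)$ if, for every $\delta>0$, $|A|\le N^\delta B$ with high probability. The random variables to which we apply this have all moments bounded by powers of $N$. So $\prec$ can be used under an expectation at the cost of an additive $N^{-C}$ with $C$ arbitrary, which we suppress. The symbols $\lesssim$ and $\asymp$ hide constants.

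For $z\in\mathbb C\setminus\mathbb R$ put
$$G=(H-z)^{-1},\qquad m=\langle G\rangle,\qquad \eta=|\operatorname{Im}z|,\qquad y=\frac1{n\eta}.$$
All estimates are uniform on the domain $\mathbf S=\{z:|\operatorname{Re}z|\le3,\ n^{-3/4}\le\eta\le1\}$.

Let $\pi=\mathrm{id}\otimes\operatorname{tr}$ and $\pi'=\operatorname{tr}\otimes\mathrm{id}$ be the normalized partial traces. For a function $A$ of $H$ define
$$\|A\|_*=\max\big\{\|\pi(|A|)\|,\ \|\pi'(|A|)\|\big\}.$$
This quantity is monotone in $|A|$ and subadditive. We write $\|W\|_p=(\operatorname{tr}|W|^p)^{1/p}$.

### 4.1 A bound for tensor contractions

A pair $(U,V)$ of random $N\times N$ matrices *represents* $A\in M_N\otimes M_N$ if
$$A_{(a,b),(c,d)}=N\,\mathbb E\,U_{ab}\overline{V_{cd}}.$$
The following rules are checked by writing out the entries.

* **(R1)** $\pi(A)=\mathbb E\,UV^*$ and $\langle A\rangle=\mathbb E\operatorname{tr}UV^*$.
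* **(R2)** $(\xi\otimes\upsilon)A$ is represented by $(\xi U\upsilon^{T},V)$.
* **(R3)** If an independent pair $(U',V')$ represents $A'$, then $AA'$ is represented by $\big(n\operatorname{tr}(V^*U')\,U,\ V'\big)$.
* **(R4)** The identity is represented by $(g,g)$, where $g$ is a complex Ginibre matrix with entries of variance $1/N$. Moreover,
$$\mathbb E\operatorname{tr}(gMg^*M')=\operatorname{tr}M\operatorname{tr}M',\qquad \mathbb E\operatorname{tr}(gM)\operatorname{tr}(g^*M')=n^{-1}\operatorname{tr}(MM').\tag{4.1}$$
The formulas (4.1) also hold when $g=g^*$ is a GUE matrix.

**Definition.** A *network* $\mathcal N$ consists of finitely many vertices $v$, each carrying a matrix $A_v$, and a collection of cyclic words. Each letter $U_v$ and each letter $V_v^*$ occurs exactly once, and letters of the two types alternate. Its value, also denoted by $\mathcal N$, is
$$\mathbb E\prod_{\text{words}}\operatorname{tr}(\text{word}),$$
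where the pairs $(U_v,V_v)$ are independent and represent the $A_v$. Only these pairs are averaged. When stated, the words may also contain further $N\times N$ matrices, called *insertions*.

The value is multilinear in the $A_v$ and does not depend on the representations. We write $\mathcal N[v\to B]$ for the network with $A_v$ replaced by $B$. A product of networks is a network. A vertex is *isolated* if $U_vV_v^*$ is one of the words; it then contributes the factor $\langle A_v\rangle$.

By (R3), a word $V_v^*U_w$ with $v\ne w$ *fuses* $v$ and $w$ into one vertex carrying $A_vA_w/n$. By (R4), $\mathcal N[v\to1]$ is $1$ or $n^{-1}$ times a network without the vertex $v$.

**Lemma 4.1.** *Suppose that every $A_v$ is a function of $H$. If the insertions are $W_1,\dots,W_j$ and $\sum_i1/p_i\le1$, then*
$$|\mathcal N|\le\prod_v\big(C\log N\,\|A_v\|_*\big)\prod_i\|W_i\|_{p_i}.$$

*Proof.* Write $A=O|A|$ with $O$ unitary and commuting with $|A|$. Let $\chi$ be a standard complex Gaussian vector in $\mathbb C^N\otimes\mathbb C^N$. Regard $N^{-1/2}O|A|^{1/2}\chi$ and $N^{-1/2}|A|^{1/2}\chi$ as $N\times N$ matrices $U$ and $V$. This pair represents $A$, and
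$$\mathbb E\,UU^*=\mathbb E\,VV^*=\pi(|A|),\qquad \mathbb E\,U^*U=\mathbb E\,V^*V=\pi'(|A|)^T .$$
A centered Gaussian $N\times N$ matrix satisfies $\mathbb E\|U\|^2\le C\log N\max\{\|\mathbb EUU^*\|,\|\mathbb EU^*U\|\}$, by the tail bound in [22, Theorem 4.1.1]. Hence $\mathbb E\|U\|\|V\|\le C\log N\,\|A\|_*$. Apply Hölder's inequality to each trace and use the independence of the pairs. ∎

### 4.2 Integration by parts

Let $\xi_1,\dots,\xi_r,\upsilon_1,\dots,\upsilon_r$ be auxiliary independent GUE matrices, and put $\upsilon_0=\upsilon_r$. Define
$$Z_t=\xi_{\lceil t/2\rceil}\otimes\upsilon_{\lfloor t/2\rfloor},\qquad 1\le t\le2r.$$
These directions form a ring, in which neighbours share an auxiliary matrix, alternately in the first and the second factor. Let $F(M)[Z]$ be smooth in the Hermitian matrix $M$ and linear in $Z$. Put
$$\mathcal C_r(M)=\mathbb E_{\xi,\upsilon}\ \partial_{Z_2}\cdots\partial_{Z_{2r}}F(M)[Z_1],$$
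where $\partial_Z$ is the derivative in $M$ in the direction $Z$.

**Lemma 4.2.** *For every fixed $L\ge1$,*
$$\mathbb EF(H)[H]=\sum_{r=1}^L\gamma_rk^{1-r}\,\mathbb E\,\mathcal C_r(\rho_rH)+\gamma_*k^{-L}\,\mathbb E\,\mathcal C_*(\rho_*H).$$
*Here $\gamma_1=1$ and every $\gamma$ is $1+O(1/D)$. Each $\rho\in[0,1]$ is random and independent of $H$, with $\mathbb E(1-\rho)^p\lesssim D^{-p}$ for every $p$, and*
$$\mathbb E(1-\rho_1)=2/D+O(D^{-2}).$$
*The remainder $\mathcal C_*$ is defined like $\mathcal C_{L+1}$, except that one auxiliary matrix is replaced by a random matrix of norm $O_\prec(1)$.*

*Proof.* In this proof $X_i,Y_i$ denote the factors of $H$, that is, the original matrices divided by $R_X$ and $R_Y$. In coordinates in which the GUE is standard Gaussian, $(X_i)_i$ is a uniform point $x$ on the sphere of radius $\sqrt D$ in $\mathbb R^D$.

Say that $x$ is at *level* $h$ if it is instead the projection to $\mathbb R^D$ of a uniform point on the sphere of radius $\sqrt D$ in $\mathbb R^{D+2h}$. Write $\mathbb E_h$ for the corresponding expectation. For $h\ge1$ the density of $x$ is proportional to $(D-|x|^2)^{h-1}$ on the ball. Integration by parts, or the divergence theorem if $h=0$, gives
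$$\mathbb E_h[x_af]=c_h\mathbb E_{h+1}[\partial_af],\qquad c_h=\frac D{D+2h}.\tag{4.2}$$
Applying this twice,
$$\mathbb E_h[x_ax_bf]=c_h\delta_{ab}\,\mathbb E_{h+1}f+c_hc_{h+1}\,\mathbb E_{h+2}[\partial_a\partial_bf].\tag{4.3}$$
The same holds for $(Y_i)_i$, with its own level.

By symmetry in $i$, we have $\mathbb EF[H]=k^{1/2}\,\mathbb EF[X_1\otimes Y_1]$. Using (4.2) in $X_1$, this equals
$$\mathbb E\,\partial_{\xi_1\otimes Y_1}F[\xi_1\otimes Y_1]\quad\text{at levels }(1,0).$$
The directions here form a path whose two ends contain $Y_1$ explicitly. Apply (4.3) to these two copies of $Y_1$. The first term of (4.3) replaces both by one new auxiliary matrix, which closes the path into a ring. The second term attaches a new direction to each end and produces a factor $1/k$; the new ends contain $X_1$ explicitly.

Repeat this step, alternating between the factors. The ring of length $2r$ appears at levels $(r,r)$, with coefficient $k^{1-r}\prod_{h<r}c_h^2$. After $L$ steps, the open path of length $2L+2$ is the remainder.

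Finally, a point at level $h\ge1$ is a point at level $0$ times an independent $\rho$ with $\rho^2\sim\mathrm{Beta}(D/2,h)$. Thus $\mathbb E(1-\rho)=h/D+O(D^{-2})$ and $\mathbb E(1-\rho)^p\lesssim D^{-p}$. Multiplying the factors for the two tuples gives the stated properties. Also $\|X_1\|,\|Y_1\|\prec1$ at every level. ∎

We will apply Lemma 4.2 to
$$F[Z]=\mathcal N[v\to ZA_v]\,\Phi,$$
where the vertices carry products of resolvents and $\Phi$ is a polynomial in variables $m_j=\langle G_j\rangle$, $G_j=G(z_j)$.

Since $\partial_ZG=-GZG$, each derivative $\partial_{Z_t}$ cuts a vertex into a left piece $A'$ and a right piece $A''$, with a minus sign. By (R2) and (R3) it creates a factor $n\operatorname{tr}(\xi U_t\upsilon^TM_t)$. Here $M_t$ is the letter $V^*$ of the piece to the left of $Z_t$, and $U_t$ is the letter $U$ of the piece to its right. The direction $Z_1$ lies in an existing word, which we write as $\operatorname{tr}(\xi U_1\upsilon^TM_1)$.

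Average over the auxiliary matrices by (4.1). The first $2r-1$ averages each merge two traces, and the last one splits a trace. Therefore
$$n^{2r-1}\,\mathbb E\prod_{t=1}^{2r}\operatorname{tr}\big(\xi_{\lceil t/2\rceil}U_t\upsilon^T_{\lfloor t/2\rfloor}M_t\big)=\operatorname{tr}(M_1U_2M_3\cdots U_{2r})\operatorname{tr}(M_{2r}U_{2r-1}\cdots M_2U_1).\tag{4.4}$$
No power of $n$ is left over. We record three consequences.

* **(F1)** Every term of $\mathcal C_r$ produced by Leibniz' rule is minus a network times a derivative of $\Phi$. The same holds for $\mathcal C_*$, with two insertions of norm $O_\prec(1)$, because there the last average is omitted.
* **(F2)** If a variable $m_j$ of $\Phi$ is differentiated, its word $UV^*$ is untouched by (4.4). This word fuses the two outer pieces into a vertex carrying $G_j^2/n$.
* **(F3)** Let $r=1$. If the derivative falls on $A_v$, the term is $-\langle A'\rangle\,\mathcal N[v\to A'']\,\Phi$. Otherwise the word $M_2U_1$ fuses $A'$ and $A_v$ into $A'A_v/n$. In particular, a derivative falling on $m_j$ produces the vertex $G_j^2A_v/n^2$.

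The factors $\rho$ have little effect. We have $1-\rho\prec1/D$ and
$$(\rho H-z)^{-1}-G=(1-\rho)HG(\rho H-z)^{-1}.$$
So, with high probability, for every fixed product $A$ of resolvents at points of $\mathbf S$ with imaginary parts of order $\eta$,
$$|(\rho H-z)^{-1}-G|\lesssim(1-\rho)\big(|G|+|G|^2\big),\qquad |A(\rho H)-A(H)|\lesssim\frac{1-\rho}\eta\,|A(H)|.\tag{4.5}$$
Note that $(1-\rho)/\eta\prec y/k$.

## 5 Local law for the partial traces

**Proposition 5.1.** *There is $c>0$ such that the following hold for $z\in\mathbf S$.*

*(a) $\|G\|_*\prec1$ and $|1+zm+m^2|\prec N^{-c}$.*

*(b) If $\varphi\gtrsim\eta+y$ is deterministic and $|\operatorname{Im}m|\prec\varphi$, then $\|G^2\|_*\prec\varphi/\eta$.*

*Proof.* Let $\operatorname{Im}z>0$ and $J=GG^*=|G^2|$. Exchanging the two tuples shows that any estimate for $\pi$ also holds for $\pi'$.

Let $A$ be $G$ or $J$, and write $\partial_ZA=-\sum A'ZA''$. The pair $(A',A'')$ is $(G,G)$ in the first case, and runs over $(G,J)$ and $(J,G^*)$ in the second. Put
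$$\Theta=\sum\langle A'\rangle\pi(A''),\qquad \Delta=\pi(HA)+\Theta.$$
Since $HG=1+zG$,
$$\Delta=\begin{cases}1+(z+m)\pi(G),&A=G,\\ (z+m)\pi(J)+(1+\langle J\rangle)\pi(G^*),&A=J.\end{cases}\tag{5.1}$$
Suppose that $\|G\|_*\prec N^\delta$ and $\|A\|_*\prec\Lambda$, where $\delta\ge0$ and $\Lambda\ge1$ are deterministic. We claim that, with an absolute constant $C$,
$$\|\Delta\|\prec d:=N^{C\delta}\Big[(k^{-1}+y)^{1/4}\Lambda+\mathbf 1_{A=J}\Big(\frac\Lambda{n\eta^2}\Big)^{1/2}\Big].\tag{5.2}$$

Fix $p$, and put $x=\|\Delta\|_{2p}$ and $W=\Delta^*(\Delta\Delta^*)^{p-1}$. Then
$$\mathbb Ex^{2p}=\mathbb E\operatorname{tr}\pi(HA)W+\mathbb E\operatorname{tr}\Theta W .$$
Apply Lemma 4.2 with $L=1$ to $F[Z]=\operatorname{tr}\pi(ZA)W$, where $W$ is a function of $H$ through (5.1). Differentiated factors of $W$ are written as words by (R1). The other factors are insertions, which we estimate in $\|\cdot\|_{2p}$ by Lemma 4.1. By (4.5), passing from $H$ to $\rho H$ changes $\Delta$ and $\Theta$ by $O_\prec(N^{C\delta}y\Lambda)$ in norm. There are three kinds of terms.

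1. If $r=1$ and the derivative falls on $A$, (F3) gives $-\mathbb E\operatorname{tr}\Theta W$ evaluated at $\rho_1H$. This cancels $\mathbb E\operatorname{tr}\Theta W$ up to $O_\prec\big(d\,\mathbb E(x+d)^{2p-1}\big)$.

2. If $r=1$ and the derivative falls on a factor of $W$, (F3) produces a fused vertex $A'A/n$. When $A'$ is $G$ or $G^*$, its norm $\|\cdot\|_*$ is $O_\prec(y\Lambda)$, and the other vertices contribute $O_\prec(N^{C\delta}\Lambda)$. When $A'=J$, its norm is $O_\prec(\Lambda/(n\eta^2))$, and no other vertex carries $J$. In both cases the term is $O_\prec\big(d^2\,\mathbb E(x+d)^{2p-2}\big)$.

3. In the remainder, $s\le3$ factors of $W$ are differentiated. The number of vertices is bounded by an absolute constant, and at most $s+1$ of them carry $J$. The term is $O_\prec\big(k^{-1}N^{C\delta}\Lambda^{s+1}\,\mathbb E(x+d)^{2p-1-s}\big)$.

Hence $\mathbb Ex^{2p}\prec d\,\mathbb E(x+d)^{2p-1}$, and so $\mathbb Ex^{2p}\prec d^{2p}$. Since $\|\Delta\|\le N^{1/2p}x$ and $p$ is arbitrary, (5.2) follows.

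*Part (a).* Fix $E=\operatorname{Re}z$ and a small $\delta>0$. Suppose that $\|\pi(G)\|+\|\pi'(G)\|\prec1$ at $E+i\eta'$ for all $\eta'\in[\eta_0,1]$. This is trivially true for $\eta_0=1$. For $N^{-\delta}\eta_0\le\eta\le\eta_0$, comparison of the functions on the spectrum gives
$$|G(E+i\eta)|\le N^\delta|G(E+i\eta_0)|,\qquad |G(E+i\eta_0)|\lesssim1+\sum_{j\ge0:\ 2^j\eta_0\le1}\operatorname{Im}G(E+i2^j\eta_0).\tag{5.3}$$
Thus $\|G(E+i\eta)\|_*\prec N^\delta$.

If $\delta$ is small enough, (5.2) with $A=G$ gives $\|\Delta\|\prec N^{-c}$. Taking the trace gives $|1+zm+m^2|\prec N^{-c}$. So with high probability $|m|\lesssim1$ and $|z+m|\gtrsim1$. Then (5.1) gives $\|\pi(G)\|\prec1$ at $E+i\eta$.

Finitely many such steps cover $\mathbf S$. The second inequality in (5.3) then gives $\|G\|_*\prec1$.

*Part (b).* Use (5.2) with $A=J$ and $\delta=0$. We have $\langle J\rangle=\operatorname{Im}m/\eta$, $|z+m|\gtrsim1$ and $1/(n\eta^2)\lesssim\varphi/\eta$. By (5.1),
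$$\|J\|_*\prec\Lambda\quad\Longrightarrow\quad\|J\|_*\prec\frac\varphi\eta+N^{-c}\Lambda+\Big(\frac{\Lambda\varphi}\eta\Big)^{1/2}.$$
Start from $\Lambda=\eta^{-2}$ and iterate. For any $\delta'>0$, finitely many steps give $\|J\|_*\prec N^{\delta'}\varphi/\eta$. ∎

## 6 The loop equation

Fix $L=\lceil2/\varepsilon\rceil+1$, so that $k^{1-L}\le1/n$. Let $z,z_1,\dots,z_q\in\mathbf S$ have imaginary parts of absolute value comparable to $\eta$. Suppose that $|\operatorname{Im}m|\prec\varphi$ at all these points, where $\varphi$ is deterministic and $\eta+y\lesssim\varphi\lesssim1$. Put $\theta=\varphi y$. By Proposition 5.1,
$$\|G\|_*\prec1,\qquad\|G^2/n\|_*\prec\theta,\qquad\|G-G^*\|_*\prec\varphi,\qquad n^{-1}+y^2\lesssim\theta\lesssim y,\tag{6.1}$$
and likewise for the $G_j$.

Let $\Phi$ be a polynomial in $m_1,\dots,m_q$ of bounded degree, with deterministic coefficients bounded by a power of $N$. Define
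$$\Phi_s=\mathbb E\sum_{|\alpha|=s}|\partial^\alpha\Phi|,\qquad\mathcal E=\theta\Phi_0+\theta y\,\Phi_1+\sum_{s\ge2}\theta^s\Phi_s .$$
The point $z$ is treated as a separate variable even if it equals some $z_j$. Every statement below is made for $z$ and $\bar z$ at once, with the same $z_j$ and $\Phi$.

Call a random variable $\mathcal B(z)$, not depending on $\Phi$, *admissible* if
$$|\mathcal B(z)|\prec\theta,\qquad|\mathcal B(z)-\mathcal B(\bar z)|\prec\theta\varphi .$$
We write $A\equiv B$ if there are admissible $\mathcal B_j$ such that
$$A-B=\frac1k\sum_j\mathbb E[\mathcal B_j\,\partial_j\Phi]+O_\prec(\mathcal E).$$

**Proposition 6.1.** *There is a polynomial $Q$ with integer coefficients, depending only on $L$, such that $Q(m,0)=2m^4$ and*
$$P(z,m)=1+zm+m^2+k^{-1}Q(m,k^{-1})$$
*satisfies*
$$k\Big(\mathbb E[P(z,m)\Phi]+n^{-2}\sum_j\mathbb E[\langle GG_j^2\rangle\,\partial_j\Phi]\Big)\equiv0.\tag{6.2}$$

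A vertex is *plain* if it carries $G$ or some $G_j$, and *marked* if it carries some $G_j^2/n$. A network is *plain* if all its vertices are plain. It is *marked* if exactly one vertex is marked and the others are plain. By Lemma 4.1 and (6.1), a plain network is $O_\prec(1)$. A marked network is admissible, as one sees by replacing $G$ with $G^*$ one vertex at a time.

### 6.1 Reduction of networks

**Lemma 6.2.** *(a) If $\mathcal N$ is plain, then*
$$\mathbb E\big[\mathcal N[v\to HA_v]\Phi\big]\equiv-\mathbb E[\langle A_v\rangle\mathcal N\Phi]-\sum_{r=2}^Lk^{1-r}\sum_{\mathcal N'}\mathbb E[\mathcal N'\Phi].$$
*For each $r$, the inner sum runs over a finite list of plain networks, determined by the words of $\mathcal N$ and by $v$. Their vertices carry only resolvents that occur in $\mathcal N$.*

*(b) If $\mathcal N$ is marked and $v$ is plain, then*
$$\mathbb E\big[\mathcal N[v\to HA_v]\,\partial_j\Phi\big]\equiv-\mathbb E[\langle A_v\rangle\mathcal N\,\partial_j\Phi].$$

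*(c) $n^{-1}\mathbb E[m^2\langle HG_j^2\rangle\,\partial_j\Phi]\equiv-2n^{-1}\mathbb E[m^2m_j\langle G_j^2\rangle\,\partial_j\Phi]$.*

*Proof.* We first remove the factors $\rho$ and $\gamma$ of Lemma 4.2. By (4.5), replacing $H$ with $\rho H$ changes a plain vertex by $O_\prec(\theta/k)$ and a marked vertex by $O_\prec(\theta y/k)$, in the norm $\|\cdot\|_*$. Expand $\Phi$ in the increments $m_j(\rho H)-m_j=O_\prec(\theta/k)$.

For plain $\mathcal N$, the change in $\mathbb E[\mathcal N\Phi]$ is $\equiv0$. Indeed, the coefficient of $\partial_j\Phi$ is $\mathcal N(\rho H)(m_j(\rho H)-m_j)$, which is $k^{-1}$ times an admissible variable, and the rest is $O_\prec(\mathcal E)$. For marked $\mathcal N$, the change in $\mathbb E[\mathcal N\partial_j\Phi]$ is $O_\prec(\mathcal E)$. The same expansion shows that $\mathcal E$ evaluated at $\rho H$ is $O_\prec(\mathcal E)$. Replacing $\gamma_r$ by $1$ also costs $O_\prec(\mathcal E)$.

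(a) Apply Lemma 4.2. For $r=1$ use (F3). The derivative on $A_v$ gives the first term on the right. A derivative on another vertex gives $O_\prec(\theta\Phi_0)$, and a derivative on $\Phi$ gives $O_\prec(\theta y\Phi_1)$.

For $r\ge2$, consider a term containing a derivative of $\Phi$ of order $s$. By (F1) and (F2), its network has $s$ marked vertices. The terms with $s=0$ form the lists. Those with $s=1$ are $k^{1-r}$ times a marked network times $\partial_j\Phi$, and so are $\equiv0$. Those with $s\ge2$ are $O_\prec(k^{1-r}\theta^s\Phi_s)$. The remainder is $O_\prec(k^{-L}\sum_s\theta^s\Phi_s)=O_\prec(\mathcal E/k)$.

(b), (c) Apply Lemma 4.2 with $\partial_j\Phi$ in place of $\Phi$. For (c), take $\mathcal N=m^2\langle G_j^2/n\rangle$ and let $v$ be its marked vertex. We use
$$\partial_ZG_j^2=-G_jZG_j^2-G_j^2ZG_j,$$
so that cutting a marked vertex leaves exactly one marked piece.

For $r=1$, the derivative on $A_v$ gives the stated right sides. A derivative on another vertex gives $O_\prec(\theta y\Phi_1)$ by (F3). For $r\ge2$, the terms in which $\partial_j\Phi$ is not differentiated are $k^{1-r}$ times marked networks times $\partial_j\Phi$, and so are $\equiv0$. For every $r$, a term with a further derivative of order $s\ge1$ on $\partial_j\Phi$ is $O_\prec(\theta^{s+1}\Phi_{s+1})$. The remainder is $O_\prec(\mathcal E)$. ∎

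**Lemma 6.3.** *(a) Suppose that all $j$ vertices of $\mathcal N$ carry $G$. Then*
$$\mathbb E[\mathcal N\Phi]\equiv\mathbb E[p_{\mathcal N}(m,k^{-1})\Phi]$$
*for an integer polynomial $p_{\mathcal N}$ that depends only on the words of $\mathcal N$ and on $L$. If $\mathcal N$ equals $1$ when every vertex carries the identity, then $p_{\mathcal N}(m,0)=m^j$. Otherwise $p_{\mathcal N}(m,0)=0$.*

*(b) If $\mathcal N$ is marked, then $\mathbb E[\mathcal N\partial_j\Phi]\equiv\mathbb E[\mathcal N^\circ\partial_j\Phi]$, where $\mathcal N^\circ$ is obtained by replacing every plain $A_v$ with $\langle A_v\rangle1$.*

*Proof.* Every resolvent $A$ of $H$ satisfies
$$A=\langle A\rangle1-\langle A\rangle HA+\langle HA\rangle A .$$
Insert this at a non-isolated plain vertex $v$. Regard the scalars $\langle A\rangle$ and $\langle HA\rangle$ as additional isolated vertices, and apply Lemma 6.2 to the last two terms. Their leading contributions cancel. In case (a) we obtain
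$$\mathbb E[\mathcal N\Phi]\equiv\mathbb E\big[m\,\mathcal N[v\to1]\,\Phi\big]+\sum_{r=2}^Lk^{1-r}\sum_{\mathcal N'}\pm\,\mathbb E[\mathcal N'\Phi].$$
The network $m\,\mathcal N[v\to1]$ either has a factor $1/n$, and then contributes $O_\prec(\mathcal E)$, or has fewer non-isolated vertices than $\mathcal N$. All other terms have gained a factor $1/k$.

Repeat this on every term, and discard a term when its coefficient contains $k^{1-L}\le1/n$. The procedure stops after finitely many steps. What remains are networks with only isolated vertices, that is, powers of $m$. This proves (a), including the value of $p_{\mathcal N}(m,0)$.

In case (b) the same step gives $\mathbb E[\mathcal N\partial_j\Phi]\equiv\mathbb E[\langle A_v\rangle\mathcal N[v\to1]\,\partial_j\Phi]$. Apply it to each plain vertex in turn. ∎

### 6.2 Proof of Proposition 6.1

Apply Lemma 4.2 to $F[Z]=\langle ZG\rangle\Phi$ and multiply by $k$. The left side is $k\,\mathbb E[(1+zm)\Phi]$.

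*The terms with $r=1$.* These are
$$-k\,\mathbb E[m^2\Phi]-kn^{-2}\sum_j\mathbb E[\langle GG_j^2\rangle\partial_j\Phi],$$
evaluated at $\rho_1H$. Since $n^{-2}\langle GG_j^2\rangle\prec\theta y$, (4.5) allows us to replace $\rho_1H$ by $H$ in the sum, at a cost $O_\prec(\mathcal E)$.

In the first term we use
$$m_j(\rho_1H)-m_j=(1-\rho_1)\langle HG_j^2\rangle+O_\prec(\theta y/k^2)$$
and $\mathbb E(1-\rho_1)=2/(kn)+O(D^{-2})$. Together with Lemma 6.2(c), this gives
$$\begin{aligned}-k\,\mathbb E[m^2\Phi]\Big|_{\rho_1H}&\equiv-k\,\mathbb E[m^2\Phi]-\frac2n\sum_j\mathbb E[m^2\langle HG_j^2\rangle\partial_j\Phi]\\&\equiv-k\,\mathbb E[m^2\Phi]+\frac4n\sum_j\mathbb E[m^2m_j\langle G_j^2\rangle\partial_j\Phi].\end{aligned}\tag{6.3}$$

*The terms with $r\ge2$.* These have the coefficient $k^{2-r}$, so the factors $\rho$ and $\gamma$ are removed as in Lemma 6.2. Let $s$ be the order of the derivative of $\Phi$. The remainder and the terms with $s\ge2$ are $O_\prec(\mathcal E)$. The terms with $s=1$ and $r\ge3$ are $\equiv0$.

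By Lemma 6.3(a), the terms with $s=0$ add up to $-\mathbb E[Q(m,k^{-1})\Phi]$ for an integer polynomial $Q$. To find $Q(m,0)$, take $r=2$, where
$$Z_1=\xi_1\otimes\upsilon_2,\quad Z_2=\xi_1\otimes\upsilon_1,\quad Z_3=\xi_2\otimes\upsilon_1,\quad Z_4=\xi_2\otimes\upsilon_2 .$$
Among the six orderings $(a,b,c)$ of $(2,3,4)$, the value $\mathbb E\langle Z_1Z_aZ_bZ_c\rangle$ is $1$ for $(2,3,4)$ and $(4,3,2)$, and is at most $1/n$ for the others. Hence $Q(m,0)=2m^4$.

It remains to treat $r=2$ and $s=1$. Such a term is
$$-\mathbb E\big[\langle Z_1G\cdots\rangle\,\langle G_j^2Z\cdots\rangle\,\partial_j\Phi\big],$$
with the four directions distributed between the two traces. By Lemma 6.3(b) we may replace each plain resolvent by its normalized trace. By unitary invariance of the auxiliary matrices, $G_j^2$ may then be replaced by $\langle G_j^2\rangle$.

What is left is a coefficient $\mathbb E\big[\langle\prod Z\rangle\langle\prod Z\rangle\big]$. By (4.1) it equals $1/n$ if the first trace contains exactly $Z_1,Z_2$ or exactly $Z_1,Z_4$. Each of these cases occurs twice, once for each order in the second trace. In all other cases the coefficient is $n^{-2}$, and the term is $O_\prec(\mathcal E)$. So the terms with $r=2$ and $s=1$ add up to
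$$-\frac4n\sum_j\mathbb E[m^2m_j\langle G_j^2\rangle\partial_j\Phi].$$
This cancels the last term of (6.3), and (6.2) follows. ∎

The final cancellation is the effect of dividing $T$ by $R$.

## 7 Proof of Theorem 2.2

Write $P(z,m)=m\,(z-\psi(m))$, where
$$\psi(m)=2-\frac{(m+1)^2}m-\frac{Q(m,k^{-1})}{km}.$$
For large $k$, the function $\psi$ has exactly one critical point $m_*$ in a small fixed disc around $-1$. This point is real and $m_*=-1+O(1/k)$. We define
$$E_k=\psi(m_*)=2+\frac2k+O(k^{-2}).\tag{7.1}$$
On the disc, $\psi(m)=E_k+u(m)^2$, where $u$ is analytic and real on the real axis, $u(m_*)=0$ and $u'(m_*)=1+O(1/k)$. Shrinking the disc, we have $|u'-1|\le1/2$, so $\operatorname{Im}u\asymp\operatorname{Im}m$.

Let $z=E_k+\zeta\in\mathbf S$ with $\operatorname{Im}\zeta=\eta>0$ and $|\zeta|\le c_0$, and put $a=|\zeta|^{1/2}$. If $c_0$ is a small enough constant, Proposition 5.1(a) shows that $m(z)$ lies in the disc with high probability. On this event, with $P=P(z,m(z))$ and $P'=\partial_mP$,
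$$P=m\,(\zeta-u^2),\qquad|P'|\lesssim|u|+|P|\lesssim a+|P|^{1/2},\tag{7.2}$$
and the higher derivatives of $P$ in $m$ are bounded. Put
$$\ell=n^{-2/3}+\frac1{kN}.$$

**Lemma 7.1.** *Suppose that $\eta\gtrsim n^{-2/3}$ and $a^2\gtrsim\ell$. Let $1\le\Lambda\le n^{1/10}$ be deterministic, with $\Lambda\gtrsim a/(n\eta^2)$ and $\operatorname{Im}m\prec\Lambda\eta/a$. Then $|P|\prec\Lambda^2\ell$. If moreover $\Lambda^2\ell\lesssim a^2$, then*
$$|\operatorname{Im}P|\prec\Lambda^2(\eta n^{-2/3})^{1/2}.$$

*Proof.* Use Proposition 6.1 with $z_1=z$, $z_2=\bar z$ and $\varphi=\min\{\Lambda\eta/a,1\}$. Then $\theta\le\Lambda/(na)\lesssim\Lambda n^{-2/3}$ and $y\lesssim n^{-1/3}$.

First take $\Phi=P^{p-1}\overline P^{\,p}$, and put $d=\Lambda^2\ell$ and $\omega=|P|+d$. By (7.2) and $n^{-1}\le\ell^{3/2}$,
$$\theta|P'|\lesssim\theta a\Big(1+\frac{|P|}{a^2}\Big)\lesssim\frac{\Lambda\omega}{n\ell}\le d^{1/2}\omega .$$
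Also $\theta^j\lesssim d^{j/2}\omega$ for $j\ge2$. Hence $\theta^s\Phi_s\prec d\,\mathbb E\omega^{2p-1}$ for $s\ge2$, and clearly $\theta\Phi_0\prec d\,\mathbb E\omega^{2p-1}$.

After division by $k$, the terms of (6.2) that are linear in the $\partial_j\Phi$ are bounded by
$$\theta(y+k^{-2})\Phi_1\prec(y+k^{-2})\frac\Lambda{n\ell}\,\mathbb E\omega^{2p-1}\lesssim d\,\mathbb E\omega^{2p-1},$$
because $(y+k^{-2})/n\lesssim\ell^2$. Thus $\mathbb E|P|^{2p}\prec d\,\mathbb E(|P|+d)^{2p-1}$ for every $p$, and $|P|\prec d$.

For the second claim take $\Phi=(\operatorname{Im}P)^{2p-1}$, and subtract (6.2) at $\bar z$ from (6.2) at $z$. By admissibility and $y\lesssim\varphi$,
$$\mathbb E(\operatorname{Im}P)^{2p}\prec\theta\Phi_0+\theta\varphi\,\Phi_1+\sum_{s\ge2}\theta^s\Phi_s .$$
Now put $d=\Lambda^2(\eta n^{-2/3})^{1/2}\gtrsim\Lambda^2n^{-2/3}$ and $\omega=|\operatorname{Im}P|+d$. The first claim and (7.2) give $|P'|\prec a$, so $\theta|P'|\prec\Lambda/n$. Since $a\gtrsim n^{-1/3}$, it follows that
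$$\theta\varphi|P'|\prec\Lambda^2\eta n^{-2/3}\le d^2,\qquad \theta^j|\partial_m^jP|\prec(\Lambda n^{-1/3})^j\omega\quad(j\ge1).$$
Each term on the right of the moment bound is therefore $O_\prec(d\,\mathbb E\omega^{2p-1})$. Hence $|\operatorname{Im}P|\prec d$. ∎

We shall use two elementary comparisons of Poisson kernels. If $\eta\lesssim\kappa$ and $|E-E'|\lesssim\kappa$, then
$$\operatorname{Im}m(E+i\eta)\lesssim\frac\kappa\eta\operatorname{Im}m(E'+i\kappa).\tag{7.3}$$
If, in addition, no eigenvalue lies within distance $\kappa$ of $E$, the factor $\kappa/\eta$ can be replaced by $\eta/\kappa$.

### 7.1 Convergence rate on the right edge

We prove part (i). Fix a small $\delta>0$.

*Step 1: $\|H\|\le2+o(1)$ in probability.* By Wick's formula in the $X_i$,
$$\mathbb E_X\operatorname{Tr}T^{2p}=k^{-p}\sum_\sigma w(\sigma)\sum_{i\sim\sigma}\operatorname{Tr}(Y_{i_1}\cdots Y_{i_{2p}}).$$
Here $\sigma$ runs over the pairings of $2p$ points, and $i\sim\sigma$ means that paired indices agree. The weights $w(\sigma)\ge0$ add up to $\mathbb E\operatorname{Tr}X_1^{2p}$.

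For every pairing, the inner sum has absolute value at most $N\|\sum_iY_i^2\|^p$; see [6, 12]. Symmetrization and the Gaussian matrix bound quoted in Lemma 4.1 give
$$\mathbb E\Big\|k^{-1}\sum_i(Y_i^2-1)\Big\|\lesssim\sqrt{\log N/k}.$$
For $p=\lfloor\log^2N\rfloor$ we have $\mathbb E\operatorname{Tr}X_1^{2p}\le N(2+o(1))^{2p}$. Markov's inequality and $R\to1$ give the claim.

*Step 2: upper bound.* Let $N^{40\delta}\ell\le\kappa\le c_0/2$, and put $\eta_\kappa=N^{-\delta}n^{-1/2}\kappa^{1/4}$. Note that $N^{9\delta}n^{-2/3}\le\eta_\kappa\le\kappa$. We claim that
$$\operatorname{Im}m(E_k+\kappa+i\eta)\prec\eta/a\qquad\text{for }\eta_\kappa\le\eta\le c_0/2.\tag{7.4}$$
This is trivial at $\eta=c_0/2$. Suppose that it holds at $\eta_0$, and let $\max\{N^{-\delta}\eta_0,\eta_\kappa\}\le\eta\le\eta_0$.

By (7.3), $\operatorname{Im}m\prec N^{2\delta}\eta/a$. Also $a/(n\eta^2)\lesssim N^{2\delta}$, since $\eta\ge\eta_\kappa$. Lemma 7.1 with $\Lambda=N^{2\delta}$ gives
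$$|P|\prec N^{-36\delta}a^2,\qquad|\operatorname{Im}P|\prec\eta .$$
Recall that $u^2=\zeta-P/m$. If $\eta\ge\kappa$, then $\operatorname{Im}m\lesssim|u|\lesssim a\lesssim\eta/a$. If $\eta<\kappa$, then $|\operatorname{Re}u|\gtrsim a$, and so
$$a\operatorname{Im}m\lesssim|\operatorname{Im}u^2|\lesssim\eta+|\operatorname{Im}P|+|P|\operatorname{Im}m .$$
The last term is absorbed on the left. In both cases (7.4) holds at $\eta$. Finitely many steps prove the claim.

At $\eta=\eta_\kappa$, (7.4) reads $\operatorname{Im}m\prec N^{-2\delta}/(n\eta)$. An eigenvalue within distance $\eta$ of $E_k+\kappa$ would force $\operatorname{Im}m\ge1/(2n\eta)$. A union bound over a grid of spacing $1/n$ shows that, with high probability, $H$ has no eigenvalue in $[E_k+N^{40\delta}\ell,\ E_k+c_0/2]$. With Step 1, this gives $\lambda_1(H)\le E_k+N^{40\delta}\ell$ with probability tending to one.

*Step 3: lower bound.* Put $\kappa=N^{40\delta}\ell$. By (7.4),
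$$\operatorname{Im}m(E_k+\kappa+i\kappa)\prec\sqrt\kappa.\tag{7.5}$$
Let $z=E_k-\kappa+iN^{-\delta}\kappa$. By (7.3) and (7.5), Lemma 7.1 applies at $z$ with $\Lambda=N^{2\delta}$. So $u^2=-\kappa(1+o(1))$ with high probability. Since $\operatorname{Im}u>0$, this gives $\operatorname{Im}m(z)\gtrsim\sqrt\kappa$.

On the event $\lambda_1(H)<E_k-2\kappa$, the improved form of (7.3) gives instead $\operatorname{Im}m(z)\prec N^{-\delta}\sqrt\kappa$. So this event has probability tending to zero. As $\delta$ is arbitrary, part (i) follows. ∎

### 7.2 Universality

Now let $k\ge N^{1/3+\varepsilon}$, so that $\ell\asymp n^{-2/3}$. Put $x_i=n^{2/3}(\lambda_i(H)-E_k)$ and
$$\mathsf s(w)=n^{1/3}\big(m(E_k+n^{-2/3}w)-m_*\big)=\sum_i\frac1{x_i-w}-n^{1/3}m_* .$$
For points $w,w_1,\dots,w_q\notin\mathbb R$ and a polynomial $\Psi$ in $\mathsf s(w_1),\dots,\mathsf s(w_q)$, define
$$\mathcal L(\Psi)=\mathbb E\big[(\mathsf s(w)^2-w)\Psi\big]+\sum_j\mathbb E\Big[\partial_{w_j}\Big(\frac{\mathsf s(w)-\mathsf s(w_j)}{w-w_j}\Big)\,\partial_j\Psi\Big].$$
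Here $\partial_j$ is the derivative in the variable $\mathsf s(w_j)$, and the quotient is extended analytically to $w=w_j$. We use the following special case of the theorem of Bourgade and Huang.

**Theorem 7.2** ([4, Theorem 1.12], $\beta=2$). *Let $\mathsf s$ be the Stieltjes transform of a finite random configuration $\sum_i\delta_{x_i}$ plus a real constant, depending on $N$ and with all moments finite. Suppose that for every $q\ge0$,*
$$\mathcal L\Big(\prod_{j=1}^q\mathsf s(w_j)\Big)\to0$$
*uniformly for $w,w_1,\dots,w_q$ in compact subsets of $\mathbb C\setminus\mathbb R$. Then $\sum_i\delta_{x_i}$ converges in distribution, in the vague topology, to the Airy point process with $\beta=2$.*

*Step 1: the loop equations.* Consider points $w$ with $|w|\le2N^\delta$ and $|\operatorname{Im}w|\asymp1$. By (7.3) and (7.5), $|\operatorname{Im}m|\prec N^{60\delta}n^{-1/3}$ at the corresponding $z$. Lemma 7.1 with $\Lambda=N^{61\delta}$ and (7.2) give $\mathsf s(w)\prec N^{C\delta}$. Expanding $m$ and $u$ around $m_*$ in (7.2),
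$$n^{2/3}P=\mathsf s(w)^2-w+O_\prec\big(N^{C\delta}(k^{-1}+n^{-1/3})\big).$$

Let $\Psi$ have fixed degree and coefficients at most $N^{C\delta}$. Apply Proposition 6.1 to $\Phi=\Psi$, with $\varphi=N^{60\delta}n^{-1/3}$. Then
$$\theta\asymp N^{60\delta}n^{-2/3},\qquad y\asymp n^{-1/3},\qquad\Phi_s\prec N^{C\delta}n^{s/3}.$$
Also $\langle GG_j^2\rangle=\partial_{z_j}\frac{m(z)-m(z_j)}{z-z_j}$. Multiplying (6.2) by $n^{2/3}/k$ therefore gives
$$|\mathcal L(\Psi)|\prec N^{C\delta}\big(k^{-1}+n^{-1/3}+n^{1/3}k^{-2}\big),\tag{7.6}$$
where $C$ depends on $\Psi$ but not on $\delta$. Since $n^{1/3}k^{-2}\le N^{-2\varepsilon}$, the right side tends to zero for small $\delta$. By Theorem 7.2, $\sum_i\delta_{x_i}$ converges vaguely to the Airy point process.

*Step 2: no point escapes to $+\infty$.* We extract a moment bound from (7.6), in the manner of [5]. Let $w=x+i$ with $1\le x\le N^\delta$. Put $\mathsf s=\mathsf s(w)$, $S=\mathsf s^2-w$ and $b=\operatorname{Im}\sqrt w$, so that $0<b\le1/(2\sqrt x)$.

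Take $w_1=w$, $w_2=\bar w$ and $\Psi=S\overline S^{\,2}$. The derivatives of the difference quotients in $\mathcal L$ are at most $\sum_i|x_i-w|^{-3}\le\operatorname{Im}\mathsf s$ in absolute value. So (7.6) gives, for $\delta$ small,
$$\mathbb E|S|^4\lesssim\mathbb E\big[|\mathsf s|\operatorname{Im}\mathsf s\,|S|^2\big]+1.\tag{7.7}$$
Both factors of $S=(\mathsf s-\sqrt w)(\mathsf s+\sqrt w)$ have modulus at least $|\operatorname{Im}\mathsf s-b|$. The larger one has modulus at least $\max\{|\mathsf s|,|w|^{1/2}\}$. Hence
$$|S|\ge|\operatorname{Im}\mathsf s-b|\,\max\{|\mathsf s|,|w|^{1/2}\}.\tag{7.8}$$
Since $|\mathsf s|\le|w|^{1/2}+|S|^{1/2}$, we get
$$|\mathsf s|\operatorname{Im}\mathsf s\le|S|+b|\mathsf s|\lesssim1+|S|.$$
Then (7.7) gives $\mathbb E|S|^4\lesssim1$, uniformly in $x$.

If $x\ge4$ and some $x_i$ lies in $[x-1,x+1]$, then $\operatorname{Im}\mathsf s\ge1/2$, and (7.8) gives $|S|\ge\sqrt x/4$. This event therefore has probability $O(x^{-2})$. Sum over the integers $x\in[M,N^\delta]$, and use part (i) to exclude larger points. We obtain
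$$\limsup_{N\to\infty}\mathbb P(x_1>M)\lesssim1/M .$$
Together with vague convergence, this gives the joint convergence of $x_1,\dots,x_j$ for every fixed $j$. Since $n^{2/3}=N^{4/3}$, part (ii) is proved. ∎
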